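\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,titlesec}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\titleformat{\section}[hang]{\scshape\large\bfseries\filcenter}{\S\thesection}{4pt}{}
\titleformat{\subsection}[hang]{\scshape\bfseries}{\thesubsection.}{4pt}{}

\newcommand{\ex}{\mathop{\mathbb{E}}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{\|#1\|_{\triangle}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\V}{\mathbf{V}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\D}{\mathbb{D}}
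\newcommand{\T}{\mathbb{T}}
\newcommand{\chap}[1]{\bigskip\begin{center}{\large\bfseries\scshape #1}\end{center}}

\begin{document}

\begin{center}{\Large\bfseries\scshape Inverse theory for the directional\\ uniformity norm that controls squares}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The number of axis-parallel squares in a subset of $G\times G$ is controlled by the directional uniformity norm $\tn{\cdot}$, in which one differentiates horizontally, vertically and diagonally. We solve the inverse problem for this norm in finite abelian groups of bounded exponent, and in particular in $\mathbb{F}_p^n$ for every prime $p$. If $G$ has exponent $m$ and $f:G\times G\to\D$ satisfies $\tn f\ge c$, then
\[\Big|\ex_{x,y} f(x,y)\,g_1(x)\,g_2(y)\,g_3(y-x)\,\e(\beta(x,y))\Big|\ge\Omega_{m,c}(1)\]
for some functions $g_1,g_2,g_3:G\to\D$ and some bilinear form $\beta$. The converse also holds. We deduce a density increment for sets with an atypical number of squares, and a structure theorem for approximate 2-cocycles in the $1\%$ regime.

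The proof works with systems of non-commuting operators and ends with a naive extension with controlled errors, as in work of Mili\'cevi\'c. The main new step shows that the errors can be confined to a circle of scalars.
\end{abstract}

\section{Introduction}

This paper concerns the following family of norms, whose inverse theory was initiated by Austin~\cite{A1}.

\begin{defin}
Let $H_1,\dots,H_k$ be subgroups of a finite abelian group $X$. For $f:X\to\mathbb{C}$, put $\partial_hf(x)=f(x+h)\overline{f(x)}$. The \textit{directional uniformity norm} of $f$ is given by
\[\|f\|_{\mathsf{U}(H_1,\dots,H_k)}^{2^k}=\ex_{x\in X,\,h_1\in H_1,\dots,h_k\in H_k}\partial_{h_1}\cdots\partial_{h_k}f(x).\]
\end{defin}

When every $H_i$ equals $X$, this is the Gowers norm $\mathsf{U}^k$, which controls arithmetic progressions~\cite{Gow}. Configurations in higher dimensions require distinct subgroups. Corners in $G\times G$ are controlled by box norms, for which $k=2$. The inverse theorem for box norms is an averaging argument, and it is the starting point of Shkredov's bound for corner-free sets~\cite{Shk}. The next configuration to consider is the \textit{square}
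\[(x,y),\quad(x+d,y),\quad(x,y+d),\quad(x+d,y+d),\]
which is controlled by the norm
\[\tn f^8=\ex_{x,y,a_1,a_2,a_3\in G}\partial_{(a_1,0)}\partial_{(0,a_2)}\partial_{(a_3,a_3)}f(x,y)\]
and its mirror image. The inverse problem asks which functions with values in the unit disk $\D$ have large norm.

\medskip\noindent\textbf{Brief history.} For the Gowers norms, the inverse problem was solved in finite vector spaces by Bergelson, Tao and Ziegler~\cite{BTZ,TZ} and in cyclic groups by Green, Tao and Ziegler~\cite{GTZ}. There are now inverse theorems in groups of bounded exponent~\cite{JST} and in arbitrary finite abelian groups~\cite{CGS2}. Quasipolynomial bounds are known in a number of cases, including those of~\cite{Mgen,Mk}.

Much less is known for directional norms. Austin~\cite{A1} studied their extremizers, which are the solutions of partial difference equations, and found that group cohomology enters already for $\tn\cdot$. In ergodic theory, he described characteristic factors for three directions in $\mathbb{Z}^2$ after passing to an extension of the system~\cite{A2}. The closest finitary results are due to Mili\'cevi\'c~\cite{Mdir}, who treated $\mathsf{U}(X_1,\dots,X_k,X,\dots,X)$ for a vector space $X=X_1\oplus\dots\oplus X_k$, and to Leng~\cite{Leng}, who proved an analogue over the integers. In both works the proper subgroups are independent, whereas the three directions of $\tn\cdot$ satisfy a linear relation. We refer to Peluse~\cite{PelL,PelS} for the place of directional norms in the quantitative theory of four-point configurations. We know of no earlier inverse theorem for $\tn\cdot$, even a qualitative one for $G=\mathbb{F}_2^n$.

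\medskip\noindent\textbf{New results.} Write $\T=\mathbb{R}/\mathbb{Z}$ and $\e(t)=\exp(2\pi it)$. A \textit{bilinear form} is a map $G\times G\to\T$ that is a homomorphism in each variable.

\begin{theorem}[Inverse theorem for $\tn\cdot$]\label{main}
For all $m\in\mathbb{N}$ and $c>0$ there is $c'>0$ with the following property. Let $G$ be a finite abelian group of exponent dividing $m$, and let $f:G\times G\to\D$ satisfy $\tn f\ge c$. Then there are $g_1,g_2,g_3:G\to\D$ and a bilinear form $\beta$ such that
\[\Big|\ex_{x,y\in G} f(x,y)\,g_1(x)\,g_2(y)\,g_3(y-x)\,\e(\beta(x,y))\Big|\ge c'.\]
\end{theorem}

Any three pairwise complementary subgroups become the horizontal, vertical and diagonal ones in suitable coordinates, so the theorem covers all such triples. It has two immediate applications.

\begin{corollary}[Density increment for squares]\label{squares}
Let $G$ have exponent dividing $m$, and let $S\subseteq G\times G$ have density $\delta$. Suppose that the proportion of $(x,y,d)\in G^3$ whose square lies in $S$ differs from $\delta^4$ by at least $c$. Then $|S\cap P|\ge\delta|P|+\Omega_{m,c}(|G|^2)$ for some set of the form
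\[P=\{(x,y):x\in A_1,\ y\in A_2,\ y\pm x\in A_3,\ \beta(x,y)=\lambda\},\]
where $A_i\subseteq G$, the sign is fixed, $\beta$ is a bilinear form and $\lambda\in\T$.
\end{corollary}

\begin{corollary}[Approximate 2-cocycles]\label{cocycles}
Let $G$ have exponent dividing $m$, and let $f:G\times G\to\D$ satisfy
\[\Big|\ex_{x,y,z}f(x,y)\,f(x+y,z)\,\overline{f(x,y+z)}\,\overline{f(y,z)}\Big|\ge c.\]
Then $f$ has correlation $\Omega_{m,c}(1)$ with a function $g_1(x)g_2(y)g_3(x+y)\e(\beta(x,y))$, where $g_i:G\to\D$ and $\beta$ is a bilinear form.
\end{corollary}

Our proof uses ultraproducts and gives no explicit value of $c'$. It does not address groups of unbounded exponent or other systems of subgroups.

\subsection{Obstruction functions}

We call $g_1(x)g_2(y)g_3(y-x)\e(\beta(x,y))$ an \textit{obstruction function}, and we write $\cor(f)$ for the largest value of $|\ex f\phi|$ over all obstruction functions $\phi$. Lemma~\ref{control} shows that $\cor(f)\le\tn f$, so Theorem~\ref{main} characterizes functions of large norm. The $g_i$ may be taken to have modulus 1, in which case $\tn\phi=1$. Thus every function of large norm correlates with an extremizer.

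The bilinear form cannot be omitted. If $G=\mathbb{F}_p^n$ and $\beta(x,y)-\beta(y,x)$ has high rank, then $\e(\beta)$ has norm 1, but the symmetry argument of Green and Tao~\cite{GT} shows that it has negligible correlation with every product $g_1(x)g_2(y)g_3(y-x)$.

\subsection{Proof overview and paper organization}

The last step of the proof has a counterpart in Mili\'cevi\'c's work on the $\mathsf{U}^4$ norm in general abelian groups~\cite{Mgen}. There, a function of two variables is viewed as a system of maps indexed by one of the variables, and each additive tuple of indices produces an error. The errors are not removed. They are confined to a small set $E$, after which the system can be extended \textit{naively}: a new index is written as a sum of old ones in an arbitrary way, and the choice matters only up to $E$. We use such an extension in Step 4, though none of the theorems of~\cite{Mgen}.

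In our setting the system consists of the weighted shifts $W_t\xi(x)=f(x,x+t)\xi(x+t)$. With the normalized trace,
\[\tn f^8=\ex_{t_1-t_2+t_3-t_4=0}\big|\tr(W_{t_1}W_{t_2}^*W_{t_3}W_{t_4}^*)\big|^2.\]
Hence $t\mapsto W_t$ is an approximate projective representation. For approximate representations there is the inverse theorem of Gowers and Hatami~\cite{GH}, but the unknown scalars prevent us from applying it, and finding them is the main difficulty. We assume that Theorem~\ref{main} fails and proceed as follows.

\begin{itemize}
\item[\textbf{Step 1.}] In Section~\ref{secfreq}, we choose an extremal sequence of counterexamples. Its errors have no popular non-zero frequency.
\item[\textbf{Step 2.}] In Section~\ref{seccomm}, we discard the part of a long product of shifts that correlates with no fixed function. In the limit, left and right multiplication by the shifts act on what remains, and they commute exactly. Step 1 makes their composition Hilbert--Schmidt.
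\item[\textbf{Step 3.}] In Section~\ref{secerr}, we cut the system down until the error on \textit{every} additive tuple in a dense set is a scalar.
\item[\textbf{Step 4.}] In Section~\ref{secext}, we extend naively to a subgroup. The errors now form an exact 2-cocycle, which yields $\beta$.
\end{itemize}

Several other ideas are borrowed. The extremal choice in Step 1 is in the spirit of Austin's sated extensions~\cite{A2}. Spectral decompositions on ultraproducts were used in higher order Fourier analysis by Szegedy~\cite{Sz}, and Claim~\ref{generic} is a Hilbert space form of the stability phenomenon exploited by Hrushovski~\cite{Hr}. Step 3 resembles the construction of the obstruction cocycle in Clifford--Mackey theory.

Chapter 1 collects preliminaries, Chapter 2 carries out the four steps, and Chapter 3 deduces the results stated above.

\chap{Chapter 1: Auxiliary results}

\noindent\textbf{General notation.} Characters are homomorphisms $\chi:G\to\T$. We put $\ip fg=\ex f\overline g$ and $\hat f(\chi)=\ip f{\e(\chi)}$. For $f$ on $G\times G$, a subgroup $H\le G$ and $a,b\in G$, we write $f^{a,b}$ for the function $f(a+x,b+y)$ on $H\times H$. The class of obstruction functions is closed under translations, complex conjugation and swapping the variables.

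\section{Bilinear forms, cocycles and limits}

\begin{lemma}\label{control}
Let $f:G\times G\to\D$. For $i=1,2,3$, let $b_i$ be a $\D$-valued function of $x,y,a_1,a_2,a_3$ that does not depend on $a_i$. Then
\[|\ex f(x+a_1+a_3,\,y+a_2+a_3)\,b_1b_2b_3|\le\tn f.\]
In particular, $\cor(f)\le\tn f$.
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality once for each $a_i$. For the last assertion, note that $\tn{f\e(\beta)}=\tn f$, since $\partial_{(a_1,0)}\partial_{(0,a_2)}\e(\beta)$ is constant.
\end{proof}

A bilinear form on a subgroup need not extend to the whole group, but one on a direct summand does. Versions of the next lemma appear in~\cite{CGS1,Mgen}.

\begin{lemma}\label{summand}
Let $G$ have exponent dividing $m$.
\begin{itemize}
\item[\textbf{(i)}] A subgroup $H$ of index $M$ contains a direct summand of $G$ of index $O_{m,M}(1)$.
\item[\textbf{(ii)}] For such $H$ and any $f:G\times G\to\D$, we have $\cor(f^{a,b})\le O_{m,M}(\cor(f))$.
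\item[\textbf{(iii)}] If $A\subseteq G$ has density at least $\alpha$, then $2A-2A$ contains a direct summand of $G$ of index $O_{m,\alpha}(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{(i)} The group $H$ is the joint kernel of $M$ characters, so by iteration we may assume that $H=\ker\chi$. Write $G=\bigoplus_q(\mathbb{Z}/q\mathbb{Z})^{n_q}$, where $q$ runs over the prime powers dividing $m$. On the $q$th summand, $\chi(x)=\sum_ic_ix_i/q$. One coefficient, say $c_1$, divides all the others in $\mathbb{Z}/q\mathbb{Z}$, so $c_i=c_1d_i$. The equation $x_1+\sum_{i>1}d_ix_i=0$ defines a direct summand of index $q$ on which $\chi$ vanishes. Take the sum of these over all $q$.

\textbf{(ii)} Let $H'\le H$ be given by (i), with index $M'$ in $G$. By averaging over cosets of $H'\times H'$, some translate of $f$ has correlation at least $\cor(f^{a,b})$ on $H'\times H'$ with an obstruction function on that group. Extend the $g_i$ by zero, and extend $\beta$ using a projection $G\to H'$. This gives $\cor(f)\ge\cor(f^{a,b})/M'^2$.

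\textbf{(iii)} By Bogolyubov's lemma (see~\cite[Chapter 4]{TV}), $2A-2A$ contains the joint kernel of $O(\alpha^{-2})$ characters. Apply (i).
\end{proof}

For $\gamma:H\times H\to\T$, put $\mathrm{d}\gamma(v,w,y)=\gamma(w,y)-\gamma(v+w,y)+\gamma(v,w+y)-\gamma(v,w)$. The following lemma combines the classical description of 2-cocycles with an averaging argument as in~\cite{Kaz}.

\begin{lemma}\label{stable}
Let $H$ be a finite abelian group, and suppose that $\|\mathrm{d}\gamma\|_\T\le\varepsilon<1/5$ everywhere. Then there are a bilinear form $\beta$ and a map $g:H\to\T$ such that, for all $v,w\in H$,
\[\|\gamma(v,w)-\beta(v,w)-g(v)-g(w)+g(v+w)\|_\T\le\varepsilon.\]
\end{lemma}

\begin{proof}
Lift $\mathrm{d}\gamma$ to $\kappa:H^3\to[-\varepsilon,\varepsilon]$. The expression
\[\kappa(w,y,z)-\kappa(v+w,y,z)+\kappa(v,w+y,z)-\kappa(v,w,y+z)+\kappa(v,w,y)\]
is an integer of modulus less than 1, so it vanishes. Averaging over $z$ shows that $\sigma(v,w)=\ex_z\kappa(v,w,z)$ satisfies $\mathrm{d}\sigma=-\kappa$. Hence $\gamma'=\gamma+\sigma$ is an exact cocycle within $\varepsilon$ of $\gamma$.

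The map $\alpha(v,w)=\gamma'(v,w)-\gamma'(w,v)$ is the commutator in the central extension defined by $\gamma'$, so it is bilinear and alternating. Write $H=\bigoplus_i\langle h_i\rangle$. Define $\beta(h_i,h_j)=\alpha(h_i,h_j)$ for $i<j$, and $\beta(h_i,h_j)=0$ otherwise. Then $\gamma'-\beta$ is a symmetric cocycle, so it defines an abelian extension of $H$ by $\T$. This extension splits because $\T$ is divisible, which provides $g$.
\end{proof}

\noindent\textbf{Ultraproducts.} Fix a non-principal ultrafilter on $\mathbb{N}$, and let $\lim$ denote the limit along it. Let $\V$ be the ultraproduct of finite abelian groups $V_n$. An \textit{internal set} is an ultraproduct of subsets. A \textit{limit function} on $\V^k$ has the form $\lim F_n$, with $F_n$ uniformly bounded functions on $V_n^k$. We use the standard properties of Loeb measure (see~\cite{ES,Kei}).

\begin{fact}\label{loeb}
Each $\V^k$ carries a complete probability measure with the following properties.
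\begin{itemize}
\item Limit functions are measurable, and $\int\lim F_n=\lim\ex F_n$.
\item Every bounded measurable function agrees almost everywhere with a limit function.
\item Every set of positive measure contains an internal set of positive measure.
\item Translations, coordinate projections and invertible integer changes of variables preserve measure.
\item Fubini's theorem holds for measurable functions on $\V^k\times\V^l$.
\end{itemize}
\end{fact}

A map into a separable Hilbert space, or into the operators on it, is \textit{measurable} if its coordinates, or matrix entries, are measurable. Integrals of such maps are taken entrywise.

\chap{Chapter 2: Structure of systems of shifts}

\section{Removing popular frequencies}\label{secfreq}

In this section we pass from a failure of Theorem~\ref{main} to counterexamples whose errors have a very simple spectrum.

Let $u:V\times V\to\D$. A \textit{path} of length $\ell$ is a tuple $\p=(t_1,\dots,t_\ell)\in V^\ell$. Its \textit{displacement} is $t_1+\dots+t_\ell$, and it is \textit{closed} if its displacement is zero. Its \textit{weight} is the function
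\[w_\p(x)=\prod_{i=1}^\ell u(x+t_1+\dots+t_{i-1},\ x+t_1+\dots+t_i).\]
We say that $u$ is \textit{Hermitian} if $u(y,x)=\overline{u(x,y)}$. In that case, if $\p$ and $\p'$ have the same displacement, then $w_\p\overline{w_{\p'}}$ is the weight of the closed path that follows $\p$ and returns along $\p'$. Let $\sigma_\ell(u;\chi)$ be the average of $|\widehat{w_\p}(\chi)|^2$ over closed paths of length $\ell$.

\begin{proposition}\label{step1}
Suppose that Theorem~\ref{main} fails for some $m$. Then there are groups $V_n$ of exponent dividing $2m$, Hermitian functions $u_n:V_n\times V_n\to\D$ and sets $\Gamma_n\subseteq\hat V_n$ of size 2 such that
\begin{itemize}
\item[\textbf{(i)}] $\cor(u_n)\to0$,
\item[\textbf{(ii)}] $\liminf\sigma_8(u_n;0)>0$,
\item[\textbf{(iii)}] $\max_{\chi\notin\Gamma_n}\sigma_\ell(u_n;\chi)\to0$ for each $\ell\ge4$.
\end{itemize}
\end{proposition}

\begin{proof}
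For $F:G\times G\to\D$ and $k\ge2$, put
\[\mathsf{C}_k(F)=\ex\prod_{i\in\mathbb{Z}/k\mathbb{Z}}F(x_i,y_i)\overline{F(x_{i+1},y_i)}.\]
This is the sum of the $2k$th powers of the singular values of the operator with kernel $F$. The squares of the singular values sum to at most 1. Hence $0\le\mathsf{C}_k\le\mathsf{C}_2\le1$, and $\mathsf{C}_4\ge\mathsf{C}_2^3$ by H\"older's inequality.

For $f:G\times G\to\D$, let $\nu_k(f;\cdot)$ be the Fourier transform of $h\mapsto\mathsf{C}_k(\partial_{(h,h)}f)$. Expanding the definition gives
\begin{equation}\label{nu}
\nu_k(f;\chi)=\ex_{x_i,y_i}\Big|\ex_h\e(-\chi(h))\prod_if(x_i+h,y_i+h)\overline{f(x_{i+1}+h,y_i+h)}\Big|^2\ge0.
\end{equation}
Also $\nu_2(f;0)=\tn f^8$. Set $\Theta(f)=\sum_{k\ge2}2^{-k}\nu_k(f;0)$, so that $\tn f^8/4\le\Theta(f)\le\tn f^8/2$.

\begin{claim}\label{increment}
Let $\chi\ne0$, $H=\ker\chi$ and $k\ge2$. Then $\ex_{a,b}\Theta(f^{a,b})\ge\Theta(f)+2^{-k}\nu_k(f;\chi)$.
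\end{claim}

\begin{proof}
In the average defining $\mathsf{C}_j(F)$, fix the cosets of $H$ that contain the variables $x_i,y_i$. What remains is the trace of a product of $2j$ blocks $F^{a,b}$ and their adjoints. H\"older's inequality for Schatten norms and the AM--GM inequality bound it by the mean of $\mathsf{C}_j$ over these blocks. Thus $\mathsf{C}_j(F)\le\ex_{a,b}\mathsf{C}_j(F^{a,b})$. Take $F=\partial_{(h,h)}f$ and average over $h\in H$, to get
\[\sum_{\psi\in H^\perp}\nu_j(f;\psi)\le\ex_{a,b}\nu_j(f^{a,b};0).\]
The terms on the left are non-negative, and $0,\chi\in H^\perp$. Sum over $j$ with weights $2^{-j}$.
\end{proof}

Let $\theta^*$ be the limit, as $\delta\to0$, of $\sup\{\Theta(f):\cor(f)\le\delta\}$, where $G$ ranges over all groups of exponent dividing $m$. By assumption, $\theta^*>0$. Choose $f_n$ on $G_n\times G_n$ with $\cor(f_n)\to0$ and $\Theta(f_n)\to\theta^*$. Then, for each $k\ge2$,
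\begin{equation}\label{nofreq}
\max_{\chi\ne0}\nu_k(f_n;\chi)\to0.
\end{equation}
Indeed, kernels of characters have index at most $m$. If \eqref{nofreq} failed, Claim~\ref{increment} would give, along a subsequence, restrictions $f_n^{a,b}$ with $\Theta$ exceeding $\theta^*$ by a fixed amount. Their correlations tend to zero by Lemma~\ref{summand}(ii), contradicting the definition of $\theta^*$.

It remains to make the functions Hermitian. We drop the index $n$. Let $V=G\times\mathbb{Z}/2\mathbb{Z}$, and put
\[u((x,0),(y,1))=f(x,y),\qquad u((y,1),(x,0))=\overline{f(x,y)},\]
with $u=0$ elsewhere. Let $\Gamma$ consist of the two characters that vanish on $G$. Treating the two blocks separately gives $\cor(u)\le\cor(f)$, which proves (i).

Closed paths of odd length have weight zero, and $\sigma_{2k}(u;\chi)=\nu_k(u;\chi)$ by~\eqref{nu}. For $h\in G$ we have $\mathsf{C}_k(\partial_{(h,h)}u)=2^{1-2k}\mathsf{C}_k(\partial_{(h,h)}f)$. Hence, for every $\psi\in\hat G$,
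\[\sum_{\chi|_G=\psi}\nu_k(u;\chi)=2^{1-2k}\nu_k(f;\psi).\]
Together with~\eqref{nofreq}, this proves (iii). Finally, the terms with $h\in G$ alone give
\[\sigma_8(u;0)=\ex_{h\in V}\mathsf{C}_4(\partial_{(h,h)}u)\ge2^{-8}\nu_4(f;0)\ge2^{-8}\tn f^{24}\ge2^{-5}\Theta(f)^3,\]
which proves (ii).
\end{proof}

\section{Obtaining an exactly commuting system}\label{seccomm}

We now replace the functions $u_n$ by an object that satisfies exact identities. Let $\V$ be the ultraproduct of the groups $V_n$ from Proposition~\ref{step1}.

\begin{defin}
A \textit{commuting system} on a separable Hilbert space $\mathcal H$ is a pair of measurable maps $L,R$ from $\V^2$ to the contractions of $\mathcal H$ such that, almost everywhere,
\begin{gather}
L(t,s)^*=L(-t,s+t),\qquad R(r,s)^*=R(-r,s+r),\label{adj}\\
L(t,s+r)R(r,s)=R(r,s+t)L(t,s).\label{comm}
\end{gather}
We write $K(t,r,s)$ for the operator in~\eqref{comm}. The system is \textit{non-trivial} if $K$ is non-zero on a set of positive measure. It is \textit{uncorrelated} if
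\begin{equation}\label{uncor}
\int\ip{L(t,s)\xi(s)}{\eta(s+t)}\,g(t)\,\e(\beta(t,s))\,dt\,ds=0
\end{equation}
whenever $\xi,\eta:\V\to\mathcal H$ and $g:\V\to\mathbb{C}$ are bounded and measurable and $\beta=\lim\beta_n$ for bilinear forms $\beta_n$ on $V_n$.
\end{defin}

Bounded measurable functions of $s$ or of $s+t$ may be inserted in~\eqref{uncor}, since they can be absorbed into $\xi$ and $\eta$.

\begin{proposition}\label{step2}
There is a non-trivial uncorrelated commuting system on $\ell^2(\mathbb{N})$ whose operators $K$ satisfy $\|K\|_{\mathrm{HS}}^2\le2$ almost everywhere.
\end{proposition}

\begin{proof}
We suppress the index $n$. An expression following $\lim$ is evaluated in the group $V=V_n$.

For $s\in V$, choose a random path as follows. Take length $\ell\ge2$ with probability $2^{1-\ell}$, and then a uniformly random path of that length and of displacement $s$. Write $\mathbb{E}^s$ for the corresponding average. The operator
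\[C_s\xi=\mathbb{E}^s_\p\,\ip\xi{w_\p}\,w_\p\]
on $L^2(V)$ is positive and has trace at most 1. Let $\lambda_1(s)\ge\lambda_2(s)\ge\dots$ be its eigenvalues and $\zeta_{s,1},\zeta_{s,2},\dots$ corresponding orthonormal eigenvectors. Both are taken to be zero beyond index $|V|$. Then
\begin{equation}\label{eigen}
\mathbb{E}^s_\p\ip{w_\p}{\zeta_{s,i}}\overline{\ip{w_\p}{\zeta_{s,j}}}=\lambda_j(s)\delta_{ij},\qquad\lambda_j(s)\le1/j,\qquad\sqrt{\lambda_j(s)}\,\|\zeta_{s,j}\|_\infty\le1.
\end{equation}
The last bound follows from $\lambda_j(s)\zeta_{s,j}=C_s\zeta_{s,j}$ and the Cauchy--Schwarz inequality.

For $s\in\V$, put $\Lambda_j(s)=\lim\lambda_j(s)$, $I(s)=\{j:\Lambda_j(s)>0\}$ and $\mathcal E_s=\ell^2(I(s))\subseteq\ell^2(\mathbb{N})$. To a path $\p\in\V^\ell$ of displacement $s$ we attach the vector
\[\omega(\p)=\big(\lim\ip{w_\p}{\zeta_{s,j}}\big)_{j\in\mathbb{N}},\]
which has norm at most 1. Paths of length $\ell$ and displacement $s$ are parametrized by $\V^{\ell-1}$. The phrase `almost every path' refers to each length $\ell\ge2$ separately.

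\begin{claim}\label{generic}
Fix $s\in\V$, and consider paths $\p$ of displacement $s$.
\begin{itemize}
\item[\textbf{(i)}] Almost every $\omega(\p)$ lies in $\mathcal E_s$. A vector of $\mathcal E_s$ that is orthogonal to almost every $\omega(\p)$ is zero.
\item[\textbf{(ii)}] Let $v=v_n\in L^2(V_n)$ have norm at most 1. Then, for almost every $\p$,
\[\lim\ip{w_\p}v=\sum_j\omega(\p)_j\lim\ip{\zeta_{s,j}}v.\]
\end{itemize}
\end{claim}

\begin{proof}
By~\eqref{eigen}, the identity
\[\sum_{\ell\ge2}2^{1-\ell}\int|\ip{\omega(\p)}\xi|^2\,d\p=\sum_j\Lambda_j(s)|\xi_j|^2\]
holds for finitely supported $\xi$, and hence for all $\xi\in\ell^2$. This gives (i).

For (ii), let $v'$ be the component of $v$ orthogonal to $\zeta_{s,1},\dots,\zeta_{s,J}$. The average of $|\ip{w_\p}{v'}|^2$ over paths of length $\ell$ is at most $2^{\ell-1}\ip{C_sv'}{v'}\le2^{\ell-1}/J$. So the partial sums of the series converge to $\lim\ip{w_\p}v$ in $L^2$. They also converge pointwise, by the Cauchy--Schwarz inequality.
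\end{proof}

\noindent\textbf{Defining the system.} Consider the contractions of $L^2(V)$ given by
\[\mathsf L_t\xi(x)=u(x,x+t)\,\xi(x+t),\qquad\mathsf R_{r,s}\xi(x)=\xi(x)\,u(x+s,x+s+r).\]
If $\p$ has displacement $s$, then $\mathsf L_tw_\p=w_{(t,\p)}$ and $\mathsf R_{r,s}w_\p=w_{(\p,r)}$. Since $u$ is Hermitian, $\mathsf L_t^*=\mathsf L_{-t}$ and $\mathsf R_{r,s}^*=\mathsf R_{-r,s+r}$.

For a sequence of contractions $M$, let $[M]_{s',s}$ be the matrix whose $(i,j)$ entry is $\lim\ip{M\zeta_{s,j}}{\zeta_{s',i}}$ when $i\in I(s')$ and $j\in I(s)$, and is zero otherwise. It is a contraction of $\ell^2$. Put
\[L(t,s)=[\mathsf L_t]_{s+t,s},\qquad R(r,s)=[\mathsf R_{r,s}]_{s+r,s},\qquad K(t,r,s)=[\mathsf L_t\mathsf R_{r,s}]_{s+t+r,s}.\]
These maps are measurable, and \eqref{adj} holds.

Apply Claim~\ref{generic}(ii) with $v=M^*\zeta_{s',i}$ for each $i$. Together with part (i) and Fubini's theorem, this shows that for almost all $t,r,\p$, with $s$ the displacement of $\p$,
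\begin{equation}\label{action}
L(t,s)\omega(\p)=\omega(t,\p),\qquad R(r,s)\omega(\p)=\omega(\p,r),\qquad K(t,r,s)\omega(\p)=\omega(t,\p,r).
\end{equation}
So, for almost every $(t,r,s)$, both sides of~\eqref{comm} agree with $K(t,r,s)$ on almost every $\omega(\p)$. All three operators vanish on $\mathcal E_s^\perp$, so they coincide by Claim~\ref{generic}(i).

\medskip\noindent\textbf{The system is non-trivial.} Let $\p,\p'$ be independent paths of length 4 with a common, uniformly random displacement. Then $\ex|\ip{w_\p}{w_{\p'}}|^2=\sigma_8(u;0)$, which is bounded away from zero. By Claim~\ref{generic}(ii), $\lim\ip{w_\p}{w_{\p'}}=\ip{\omega(\p)}{\omega(\p')}$ almost everywhere. Hence $\omega$ is non-zero on a subset of $\V^4$ of positive measure, and the last identity in~\eqref{action} gives non-triviality.

\medskip\noindent\textbf{The system is uncorrelated.} By dominated convergence, it suffices to consider, for fixed $i$ and $j$, the integral of
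\[\sqrt{\Lambda_j(s)\Lambda_i(s+t)}\,L(t,s)_{ij}\,g_1(t)g_2(s)g_3(s+t)\e(\beta(t,s)),\]
where $g_1,g_2,g_3$ are limits of $\D$-valued functions. Write $\zeta'_{s,j}=\sqrt{\lambda_j(s)}\,\zeta_{s,j}$, which is $\D$-valued by~\eqref{eigen}. The integral equals
\[\lim\ex_{x,t,s}u(x,x+t)\,\zeta'_{s,j}(x+t)\,\overline{\zeta'_{s+t,i}(x)}\,g_1(t)g_2(s)g_3(s+t)\e(\beta(t,s)).\]
Substitute $y=x+t$ and $z=x+t+s$, and fix $z$. Then $s=z-y$ depends only on $y$, and $s+t=z-x$ depends only on $x$. Moreover,
\[\beta(t,s)=\beta(x,y)+\beta(y,z-y)-\beta(x,z).\]
So $u(x,y)$ is multiplied by an obstruction function, and the average has modulus at most $\cor(u)$. This tends to zero.

\medskip\noindent\textbf{The Hilbert--Schmidt bound.} Put $s'=s+t+r$, and use $(s,s',t)$ as coordinates on $\V^3$. For $i\in I(s')$ and $j\in I(s)$,
\[K(t,r,s)_{ij}=\lim\ex_xb(x)F_{ij}(x),\qquad\text{where}\quad F_{ij}(x)=\zeta_{s,j}(x+t)\overline{\zeta_{s',i}(x)}\]
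and $b(x)=u(x,x+t)u(x+t+s,x+s')$. Since $|b|\le1$, it is enough to prove that for almost every $(s,s',t)$, every finitely supported array $(a_{ij})$ on $I(s')\times I(s)$ satisfies
\begin{equation}\label{bessel}
\lim\Big\|\sum a_{ij}F_{ij}\Big\|_2^2\le2\sum|a_{ij}|^2.
\end{equation}
Write $P_{jj'}=\zeta_{s,j}\overline{\zeta_{s,j'}}$ and $Q_{ii'}=\zeta_{s',i}\overline{\zeta_{s',i'}}$. Then
\begin{equation}\label{gram}
\ip{F_{ij}}{F_{i'j'}}=\sum_\chi\widehat{P_{jj'}}(\chi)\,\overline{\widehat{Q_{ii'}}(\chi)}\,\e(\chi(t)).
\end{equation}
For fixed $\chi$, the matrices $(\widehat{P_{jj'}}(\chi))$ and $(\widehat{Q_{ii'}}(\chi))$ represent multiplication by $\e(-\chi)$ in orthonormal bases. They are contractions, and so is their tensor product. Each of the two characters in $\Gamma$ therefore contributes at most $\sum|a_{ij}|^2$ to~\eqref{bessel}.

Let $\mathrm{err}$ be the part of~\eqref{gram} coming from $\chi\notin\Gamma$, and put
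\[\rho_s(\chi)=\mathbb{E}^s_\p\mathbb{E}^s_{\p'}\big|\widehat{w_\p\overline{w_{\p'}}}(\chi)\big|^2,\qquad\rho(\chi)=\ex_s\rho_s(\chi).\]
The eigenvector equations give
\[\lambda_j(s)\lambda_{j'}(s)P_{jj'}=\mathbb{E}^s_\p\mathbb{E}^s_{\p'}\ip{\zeta_{s,j}}{w_\p}\overline{\ip{\zeta_{s,j'}}{w_{\p'}}}\,w_\p\overline{w_{\p'}}.\]
By~\eqref{eigen} and the Cauchy--Schwarz inequality, it follows that $\lambda_j(s)\lambda_{j'}(s)|\widehat{P_{jj'}}(\chi)|^2\le\rho_s(\chi)$. The same holds for $Q_{ii'}$ and $s'$. Parseval's identity in the variable $t$ now gives
\begin{equation}\label{err}
\ex_{s,s',t}\lambda_j(s)\lambda_{j'}(s)\lambda_i(s')\lambda_{i'}(s')\,|\mathrm{err}|^2\le\sum_{\chi\notin\Gamma}\rho(\chi)^2\le\max_{\chi\notin\Gamma}\rho(\chi),
\end{equation}
because $\sum_\chi\rho_s(\chi)\le1$. For the same reason, the quantity averaged on the left is at most 1.

Finally, $\rho(\chi)=\sum_{\ell,\ell'\ge2}2^{2-\ell-\ell'}\sigma_{\ell+\ell'}(u;\chi)$, so the right side of~\eqref{err} tends to zero by Proposition~\ref{step1}(iii). Thus, for almost every $(s,s',t)$, we have $\lim\mathrm{err}=0$ for all $j,j'\in I(s)$ and $i,i'\in I(s')$. This proves~\eqref{bessel}.
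\end{proof}

\section{Confining the errors}\label{secerr}

The aim of this section is to make the errors scalar. We do so in two stages, the first of which reduces to finite dimension.

Let $(L,R)$ be a commuting system on $\mathcal H$. An \textit{operator of degree $t$} is a bounded measurable map $X$ from $\V$ to the operators on $\mathcal H$, taken up to null sets and acting on $L^2(\V,\mathcal H)$ by
\[(X\xi)(s+t)=X(s)\xi(s).\]
For almost every $t$, the maps $L_t=L(t,\cdot)$ and $R_t=R(t,\cdot)$ are operators of degree $t$, with adjoints $L_{-t}$ and $R_{-t}$. Let $\mathcal C_t$ be the set of operators of degree $t$ that commute with $R_r$ for almost every $r$. Define two positive contractions of degree 0 by
\[S(s)=\int L(t,s)^*L(t,s)\,dt,\qquad T(s)=\int R(r,s)^*R(r,s)\,dr.\]
For $\theta>0$, let $p_\theta$ and $q_\theta$ be the spectral projections of $S$ and $T$ for the interval $[\theta,1]$, taken pointwise in $s$.

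\begin{lemma}\label{commutant}
The following statements hold, as do those obtained by exchanging $L$ and $R$.
\begin{itemize}
\item[\textbf{(i)}] $\mathcal C_t\mathcal C_{t'}\subseteq\mathcal C_{t+t'}$ and $\mathcal C_t^*=\mathcal C_{-t}$. The algebra $\mathcal C_0$ contains the spectral projections of its self-adjoint elements.
\item[\textbf{(ii)}] $L_t\in\mathcal C_t$ for almost every $t$, and $S,p_\theta\in\mathcal C_0$.
\item[\textbf{(iii)}] Every element of every $\mathcal C_t$ commutes with $T$ and $q_\theta$.
\item[\textbf{(iv)}] For almost every $(r,s)$, both $R(r,s)q_\theta(s)$ and $q_\theta(s+r)R(r,s)$ tend strongly to $R(r,s)$ as $\theta\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from $R_r^*=R_{-r}$, translation invariance of the measure, and the fact that an identity $BX=XB'$ with $B,B'$ self-adjoint passes to bounded Borel functions of $B,B'$. For (ii), apply Fubini's theorem to~\eqref{comm}, and then integrate the identity $R_rL_{-t}L_t=L_{-t}L_tR_r$ over $t$. For (iii), integrate $XR_{-r}R_r=R_{-r}R_rX$ over $r$.

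For (iv), a vector in $\ker T(s)$ is killed by $R(r,s)$ for almost every $r$. By separability, $R(r,s)$ vanishes on $\ker T(s)$ almost everywhere. By~\eqref{adj}, its range is then orthogonal to $\ker T(s+r)$. Finally, $q_\theta(s)$ increases to the projection onto $(\ker T(s))^\perp$.
\end{proof}

\begin{proposition}\label{finite}
For some $D\in\mathbb{N}$, there is a non-trivial uncorrelated commuting system on $\mathbb{C}^D$.
\end{proposition}

\begin{proof}
Take the system from Proposition~\ref{step2}. By Lemma~\ref{commutant}, $S$ and $T$ commute and, for almost every $s$,
\[\int K(t,r,s)^*K(t,r,s)\,dt\,dr=\int R(r,s)^*S(s+r)R(r,s)\,dr=T(s)S(s).\]
Hence $T(s)S(s)$ has trace at most 2. Write $p=p_\theta$, $q=q_\theta$ and $\Pi=pq$. Since $\Pi\le\theta^{-2}TS$, the projection $\Pi(s)$ has rank at most $D=\lceil2\theta^{-2}\rceil$. Applying the Gram--Schmidt process to the columns of $\Pi(s)$ gives measurable partial isometries $J(s):\ell^2\to\mathbb{C}^D$ with $J(s)^*J(s)=\Pi(s)$. Put
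\[L'(t,s)=J(s+t)L(t,s)J(s)^*,\qquad R'(r,s)=J(s+r)R(r,s)J(s)^*.\]
These satisfy~\eqref{adj}. They satisfy~\eqref{uncor} as well, because $J^*$ can be absorbed into $\xi$ and $\eta$.

For almost every $(t,r)$, each of $p,L_t$ commutes with each of $q,R_r$. Therefore
\[\Pi L_t\Pi R_r\Pi=(pL_tp)(qR_rq)=\Pi R_r\Pi L_t\Pi,\]
which gives~\eqref{comm} for $(L',R')$. By Lemma~\ref{commutant}(iv), the middle expression tends strongly to $K$ almost everywhere as $\theta\to0$. So the new system is non-trivial for small $\theta$.
\end{proof}

For a system on $\mathbb{C}^D$ and an operator $X$ of degree 0, write $\tau(X)=\int\tr X(s)\,ds$.

\begin{proposition}\label{step3}
Let $(L,R)$ be a non-trivial commuting system on $\mathbb{C}^D$. Then there are non-zero projections $\pi,\pi'$ of degree 0, a set $A_0\subseteq\V$ of positive measure and a measurable function $\mu:A_0\to(0,1]$ such that the operators $U_t=\mu(t)^{-1}\pi'L_t\pi$ have the following properties.
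\begin{itemize}
\item[\textbf{(i)}] $U_t^*U_t=\pi$ and $U_tU_t^*=\pi'$ for every $t\in A_0$.
\item[\textbf{(ii)}] Whenever $a_1,\dots,a_{2k}\in A_0$ and $\sum_i(-1)^ia_i=0$, the operator $U_{a_1}^*U_{a_2}\cdots U_{a_{2k-1}}^*U_{a_{2k}}$ is a multiple of $\pi$ by a scalar of modulus 1.
\end{itemize}
\end{proposition}

\noindent\textbf{Remark.} Property (ii) has no exceptional set of tuples. This is what will allow us to make arbitrary choices in the next section.

\begin{proof}
By Lemma~\ref{commutant}(iv), $L_tq_\theta R_r$ tends to $K$ almost everywhere. So we may fix $\theta$ such that, for $q=q_\theta$, we have $L_tq\ne0$ on a set of $t$ of positive measure.

Suppose that $z\in\mathcal C_0$ is a projection with $zq\ne0$. For almost every $s$,
\[T(s)z(s)=\int R(r,s)^*z(s+r)R(r,s)\,dr.\]
The right side has norm at most $\tau(z)$. The left side has norm at least $\theta$ wherever $z(s)q(s)\ne0$. Hence $\tau(z)\ge\theta$.

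It follows that a family of pairwise orthogonal projections $z_1,\dots,z_N\in\mathcal C_0$ with all $z_iq\ne0$ has $N\le D/\theta$. Take such a family with $N$ maximal. By enlarging $z_1$, we may assume that $\sum_iz_i=1$.

\begin{claim}\label{scalar}
If $X\in z_i\mathcal C_0z_i$, then $Xq$ is a scalar multiple of $z_iq$.
\end{claim}

\begin{proof}
We may assume that $X$ is self-adjoint. For a Borel set $E\subseteq\mathbb{R}$, the projections $z_i1_E(X)$ and $z_i1_{\mathbb{R}\setminus E}(X)$ lie in $\mathcal C_0$, are orthogonal, and sum to $z_i$. By maximality of $N$, one of them is annihilated by $q$. Thus the spectral measure of $X$ on the range of $z_iq$ takes only the values 0 and 1, so it is concentrated at a point.
\end{proof}

Since $L_tq=\sum_{i,j}z_iL_tz_jq$, we can fix $i,j$ such that $z_iL_tz_jq\ne0$ on a set of $t$ of positive measure. Let $A_0$ consist of those $t$ in this set for which $L_t\in\mathcal C_t$. Put $\pi=z_jq$, $\pi'=z_iq$ and $X_t=z_iL_tz_j\in\mathcal C_t$. Then $\pi'L_t\pi=X_tq$.

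By Claim~\ref{scalar}, $X_t^*X_tq$ is a multiple of $\pi$ and $X_tX_t^*q$ is a multiple of $\pi'$. Both scalars equal $\mu(t)^2$, where $\mu(t)=\|X_tq\|$. The formula $\mu(t)^2=\tau(X_t^*X_tq)/\tau(\pi)$ shows that $\mu$ is measurable. This proves (i).

Since $q$ commutes with every $X_t$ and $X_t^*$, the product in (ii) has the form $Xq$ with $X\in z_j\mathcal C_0z_j$. It is therefore a multiple of $\pi$. By (i), it is unitary on the range of $\pi$.
\end{proof}

\section{Extending the system to a subgroup}\label{secext}

With the errors confined to scalars, we can carry out the naive extension.

\begin{proposition}\label{step4}
No non-trivial commuting system on $\mathbb{C}^D$ is uncorrelated.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{step3}. The matrix $\mu(t)^{-1}\pi'(s+t)L(t,s)\pi(s)$ is measurable in $(t,s)$ and essentially bounded, so it agrees almost everywhere on $A_0\times\V$ with a limit function $U(t,s)$. By Fact~\ref{loeb}, there is an internal set $A\subseteq A_0$ of positive measure such that $U(t,\cdot)$ represents $U_t$ for \textit{every} $t\in A$.

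By Lemma~\ref{summand}(iii), $2A-2A$ contains an ultraproduct $\mathbf H$ of direct summands $H_n\le V_n$ of bounded index. In each $V_n$, choose an arbitrary representation of each element of $H_n$. This gives, for $v\in\mathbf H$, elements $a_i(v)\in A$ with $v=-a_1(v)+a_2(v)-a_3(v)+a_4(v)$. Define
\[Z_v=U_{a_1(v)}^*U_{a_2(v)}U_{a_3(v)}^*U_{a_4(v)}.\]
This operator has degree $v$ and is unitary on the range of $\pi$. The same product, formed from the function $U$, is a limit function $Z(v,s)$ that represents $Z_v$ for every $v$.

\medskip\noindent\textbf{The errors form a cocycle.} By Proposition~\ref{step3}(ii), for all $v,w\in\mathbf H$,
\[Z_vZ_w=\gamma(v,w)Z_{v+w},\qquad|\gamma(v,w)|=1.\]
By associativity, $\gamma(v,w)\gamma(v+w,y)=\gamma(v,w+y)\gamma(w,y)$ at every point of $\mathbf H^3$. Also,
\[\gamma(v,w)=\tau(\pi)^{-1}\int\tr\big(Z(v+w,s)^*Z(v,s+w)Z(w,s)\big)\,ds,\]
so $\gamma$ is a limit function. Write $\gamma=\lim\e(\gamma_n)$ with $\gamma_n:H_n\times H_n\to\T$.

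Apply the cocycle identity at the point whose $n$th coordinate maximizes $\|\mathrm{d}\gamma_n\|_\T$. This shows that $\lim\max\|\mathrm{d}\gamma_n\|_\T=0$. By Lemma~\ref{stable},
\begin{equation}\label{gamma}
\gamma(v,w)=\e(\beta(v,w))\,g(v)\,g(w)\,\overline{g(v+w)},
\end{equation}
where $g$ is a limit function of modulus 1 and $\beta$ is a limit of bilinear forms on $H_n$. Since $H_n$ is a direct summand, we may extend these forms to $V_n$.

\medskip\noindent\textbf{Returning to $L$.} Choose $t_0\in A$ such that $A'=(A-t_0)\cap\mathbf H$ has positive measure. For $v\in A'$, Proposition~\ref{step3}(ii) gives $U_{t_0}^*U_{t_0+v}=\kappa(v)Z_v$ with $|\kappa(v)|=1$. Like $\gamma$, the function $\kappa$ is a limit function.

Put $Y_w=U_{t_0}Z_w$, represented by $Y(w,s)=U(t_0,s+w)Z(w,s)$. For all $v\in A'$ and $w\in\mathbf H$,
\[Y_{v+w}^*L_{t_0+v}Z_w=\mu(t_0+v)\,Z_{v+w}^*U_{t_0}^*U_{t_0+v}Z_w=\mu(t_0+v)\kappa(v)\gamma(v,w)\,\pi.\]
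By Fubini's theorem, we can fix $s_0$ with $\pi(s_0)\ne0$ such that, for almost every $(v,w)\in A'\times\mathbf H$,
\[Y(v+w,s_0)^*L(t_0+v,s_0+w)Z(w,s_0)=\mu(t_0+v)\kappa(v)\gamma(v,w)\,\pi(s_0).\]
Let $b$ be a unit vector in the range of $\pi(s_0)$. For $w\in\mathbf H$, define
\[\xi(s_0+w)=Z(w,s_0)b,\qquad\eta(s_0+t_0+w)=Y(w,s_0)b,\]
and let $\xi$ and $\eta$ vanish elsewhere. With $t=t_0+v$ and $s=s_0+w$, we obtain
\[\ip{L(t,s)\xi(s)}{\eta(s+t)}=\mu(t)\kappa(v)\gamma(v,w)\]
almost everywhere on $A'\times\mathbf H$.

Multiply this by $1_{A'}(v)1_{\mathbf H}(w)\overline{\kappa(v)\gamma(v,w)}$ and integrate. The result is positive, because $\mu>0$. On the other hand, by~\eqref{gamma} and bilinearity, the multiplier is the product of $\e(-\beta(t,s))$ and bounded measurable functions of $t$, of $s$ and of $s+t$. So~\eqref{uncor} fails.
\end{proof}

\chap{Chapter 3: The inverse theorem and its applications}

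\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that the theorem fails for some $m$ and $c$. Take the functions given by Proposition~\ref{step1}. Propositions~\ref{step2} and~\ref{finite} turn them into a non-trivial uncorrelated commuting system on $\mathbb{C}^D$. This contradicts Proposition~\ref{step4}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{squares}]
Let $f=1_S-\delta$. By telescoping, there is an average over squares, of modulus at least $c/4$, with $f$ at one vertex and $\D$-valued functions at the other three. Reparametrizing with $-d$ in place of $d$ exchanges opposite vertices, and the reflection $(x,y)\mapsto(x,-y)$ exchanges the two diagonals. So, after possibly reflecting $f$, we may assume that $f$ is evaluated at the vertex $(x,y)$.

Replace $(x,y,d)$ by $(x+a_1+a_3,\ y+a_2+a_3,\ d-a_1-a_2-a_3)$. The other three vertices are then independent of $a_1$, $a_2$ and $a_3$ respectively. By Lemma~\ref{control}, $\tn f\ge c/4$, and Theorem~\ref{main} applies.

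The positive and negative parts of $\operatorname{Re}g_i$ and $\operatorname{Im}g_i$ are averages of indicator functions. At the cost of a factor of 64, we may therefore assume that each $g_i$ is the indicator function of a set. These three sets, their complements and the level sets of $\beta$ partition $G\times G$ into at most $8m$ cells $P$ of the required form, and $\sum_P|\ex f1_P|\ge\Omega_{m,c}(1)$. Since $\ex f=0$, some cell has $\ex f1_P\ge\Omega_{m,c}(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cocycles}]
Replace $(x,y,z)$ by $(x+a_1+a_3,\ y-a_2-a_3,\ z+a_2)$. The second, third and fourth factors become independent of $a_3$, $a_2$ and $a_1$ respectively. By Lemma~\ref{control}, the function $\tilde f(x,y)=f(x,-y)$ satisfies $\tn{\tilde f}\ge c$. Apply Theorem~\ref{main} to $\tilde f$ and undo the reflection.
\end{proof}

\end{document}
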